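# Tautological systems, differential Galois groups and arithmetic monodromy

Claude

*Autonomous unpublished manuscript*

**Abstract.** The tautological system of a projective homogeneous space is known to have irreducible monodromy when its parameter is not an integer. We extend this to several line bundles, where the parameters vary continuously, and study the resulting groups. Under a positivity condition on one of the bundles, we compute the differential Galois group for all non-integral parameters and prove that the monodromy is arithmetic for all rational ones. For a single line bundle we find the Galois group in every case and decide when the solutions are algebraic.

## 1 Introduction

This paper is concerned with the monodromy groups of tautological systems. Such a system is a $\mathscr D$-module attached to a representation of an algebraic group, an invariant subvariety and a character of the Lie algebra [Hot98]. Tori give the GKZ-systems, and projective homogeneous spaces give equations for the periods of their hypersurfaces [LSY13, HLZ16].

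For a homogeneous space with one very ample line bundle, Görlach, Reichelt, Sevenheck, Steiner and Walther [GRSSW, Theorem 1.2] decided when the system is non-zero, described it functorially and computed its rank. They also proved that its monodromy is irreducible if the parameter is not an integer. Later work treats duality and local cohomology [GS25, GRSW26].

Once irreducibility is known, one would like to know the group itself. Its Zariski closure is the differential Galois group, which Beukers and Heckman [BH89] computed for hypergeometric equations in one variable. A finer question is whether the group is arithmetic.

For hypersurfaces in $\mathbb P^n$, arithmeticity was shown by Beauville [Bea86], using work of Ebeling and Janssen. For cyclic covers of $\mathbb P^n$, Carlson and Toledo [CT99] proved Zariski density and observed arithmeticity for double covers. On $\mathbb P^1$ there are non-arithmetic examples [DM86], and the positive results of [Ven14, MN23] require many branch points or a special relation among the exponents. We will see that on most homogeneous spaces neither condition is needed.

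**Definition 1.1.** Let $X=G/P$ be projective of dimension $n\ge1$, with $G$ semisimple and simply connected. Let $L_1,\dots,L_s$ be very ample line bundles on $X$, and put
$$W_j=H^0(X,L_j),\qquad V_j=W_j^\vee,\qquad W=\bigoplus W_j,\qquad V=\bigoplus V_j .$$
Let $Y\subset V$ be the set of tuples of non-zero vectors lying over one and the same point of $X$. It is an orbit of $G\times(\mathbb C^*)^s$.

For $\beta\in\mathbb C^s$, the **tautological system** $\tau(\beta)$ is the quotient of $\mathscr D_W$ by the left ideal generated by:

- the ideal of $\overline Y$, viewed as operators with constant coefficients;
- the vector fields of $\mathfrak g$;
- the operators $\mathrm{eu}_j+\beta_j$, where $\mathrm{eu}_j$ is the Euler field of $W_j$. ◇

For $\lambda\in W$ let $U_\lambda=X\setminus\bigcup Z(\lambda_j)$. Under the condition
$$\sum_j\beta_j\,c_1(L_j)=c_1(X),\tag{1.1}$$
there is a nowhere vanishing multivalued volume form $\Omega\prod\lambda_j^{-\beta_j}$ on $U_\lambda$. Its branches span a local system $\mathcal L$ with monodromy $q_j=e^{-2\pi i\beta_j}$ around $Z(\lambda_j)$.

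Let $N$ be the rank of $\tau(\beta)$, let $\Gamma\subset \mathrm{GL}_N(\mathbb C)$ be its monodromy group, and let $\mathcal G$ be the Zariski closure of $\Gamma$. For rational $\beta$, the group $\Gamma$ preserves an intersection form and a lattice over the integers of $\mathbb K=\mathbb Q(q_1,\dots,q_s)$, see Section 2.2. We call $\Gamma$ **arithmetic** if it has finite index in the group of isometries of this lattice that fix the radical pointwise.

**Theorem 1.2** (Proposition 2.1 and Section 6.1). *Let $\beta\in(\mathbb C\setminus\mathbb Z_{\le0})^s$.*

1. *We have $\tau(\beta)\ne0$ if and only if (1.1) holds. In that case $\tau(\beta)$ is regular holonomic, with solution space $H_n(U_\lambda,\mathcal L)$ at every $\lambda\in W$. It underlies a complex mixed Hodge module if $\beta$ is real, and it is simple if no $\beta_j$ is an integer.*

2. *Assume that (1.1) holds, that no $\beta_j$ is an integer, and that $2K_X+(n-1)L_j$ is nef for at least one $j$.*

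   (a) *If $2\beta\in\mathbb Z^s$, then $\mathcal G=\mathrm O_N$ for even $n$ and $\mathcal G=\mathrm{Sp}_N$ for odd $n$. Otherwise $\mathcal G\supseteq\mathrm{SL}_N$, and $\mathcal G=\mathrm{GL}_N$ exactly when $\beta\notin\mathbb Q^s$.*

   (b) *If $\beta\in\mathbb Q^s$, then $\Gamma$ is arithmetic.*

For $s=1$, point 1 is contained in [GRSSW]. Rank formulas for Calabi–Yau complete intersections appear in [HLYY18]. The main statement is point 2, which involves no bound on the denominators of $\beta$. A single family thus yields arithmetic groups over infinitely many cyclotomic fields.

The nefness condition is often automatic. This is the case on the Grassmannians $\mathrm{Gr}(a,b)$ with $3\le a\le b-3$ and $b\ge10$, and on complete flag varieties of dimension at least $5$. It cannot simply be dropped: $X=\mathbb P^1$ with all $L_j=\mathcal O(1)$ gives the non-arithmetic groups of [DM86].

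For the systems of [GRSSW] we need no positivity assumption and can include integral parameters.

**Theorem 1.3** (Section 6.2). *Let $s=1$ and $\beta\,c_1(L)=c_1(X)$. Put $p=b_n(X)-b_{n-2}(X)$.*

1. *The group $\Gamma$ is finite, that is, all solutions are algebraic, if and only if $2\beta>n$.*

2. *If $2\beta\le n$, then*
$$\mathcal G=\begin{cases}\{g\in\mathrm{GL}_N:\det g\in\langle e^{\pi i(n-2\beta)}\rangle\}&\text{if }2\beta\notin\mathbb Z,\\ \mathrm O_N&\text{if }n-2\beta\text{ is an odd integer},\\ \mathrm{Sp}_{N-p}\ltimes\mathrm{Hom}(\mathbb C^{N-p},\mathbb C^p)&\text{if }n-2\beta\text{ is an even integer}.\end{cases}$$

3. *If $2\beta\le n$, then $\Gamma$ is arithmetic, except possibly for $(X,L)=(\mathbb P^1,\mathcal O(d))$ with $d\ge7$ odd.*

We do not decide arithmeticity in the excluded case. There a Galois conjugate of the intersection form is definite, so $\Gamma$ has no non-trivial unipotent elements and our method does not apply.

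The proofs rest on three ingredients. The first is a hypersurface that is singular along a line and whose transversal Hessian degenerates only simply. The second is that, near this hypersurface, the monodromy contains that of a rank one local system on the line. Whatever $\beta$ is, this local system has monodromy $-1$ at the points where the Hessian degenerates, and this produces unipotent elements. The third is a criterion that passes from a small arithmetic subgroup to all of $\Gamma$.

*Outline:* Section 2 identifies $\tau(\beta)$ with a Gauss–Manin system. Section 3 constructs the singular hypersurface, Section 4 contains the group theory, and Section 5 carries out the reduction to the line. The theorems are deduced in Section 6.

*Notations:* The functors $f_+$, $f_\dagger$ and $\mathrm{FL}$ are those of [GRSSW]. A *reflection* is an automorphism $g$ with $\mathrm{rk}(g-1)=1$, and a *root* of $g$ is a vector spanning the image of $g-1$.

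## 2 Tautological systems for several line bundles

In this section we extend the functorial description of [GRSSW] and collect the facts we need about local monodromy.

### 2.1 Functorial description

Let $\iota\colon Y\to V$ be the inclusion and let $a\colon\mathcal U\to W$ be the family of the $U_\lambda$. The eigenvalue argument below is in the spirit of [GRSSW, Remark 6.14].

**Proposition 2.1.** *Point 1 of Theorem 1.2 holds. Under (1.1) there is a rank one connection $\mathscr N$ on $Y$ with*
$$\tau(\beta)\cong\mathrm{FL}(H^0\iota_\dagger\mathscr N)\cong H^0a_+\Big(\mathcal O_{\mathcal U}\prod\lambda_j^{-\beta_j}\Big).$$

*Proof.* Write $\tau(\beta)=\mathrm{FL}(\hat\tau)$. The module $\hat\tau$ is holonomic because $\overline Y$ has finitely many orbits [Hot98]. Its relations are the ideal of $\overline Y$, the vector fields of $\mathfrak g$, and $\theta_j-\beta_j$. Here $\theta_j=\sum\partial_xx$, summed over coordinates $x$ on $V_j$.

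The orbit $Y$ is closed in $V^\circ=\{v_j\ne0\text{ for all }j\}$. By [GRSSW, Corollary 4.11 and Proposition 4.25], $\hat\tau|_{V^\circ}$ is the direct image of a $\mathscr D_Y$-module $\mathscr N$. It is the module of coinvariants of the isotropy Lie algebras on the $\beta$-twisted anticanonical bundle of $Y$. These Lie algebras are isomorphic to $\mathrm{Lie}(P)$, and they act through the character given by the difference of the two sides of (1.1). Hence $\mathscr N$ is a rank one connection if (1.1) holds, and it is zero otherwise.

Let $\mathscr M$ be supported on $\{v_j=0\}$. By Kashiwara's theorem, $\theta_j$ is diagonalizable on $\mathscr M$ with eigenvalues in $\mathbb Z_{\le0}$. In an extension $0\to\mathscr M\to\mathscr M'\to\hat\tau\to0$, the generator of $\hat\tau$ therefore has a unique lift $m$ with $\theta_jm=\beta_jm$.

The defining relations can be chosen homogeneous, of degrees $i\ge0$ in $v_j$. Such a relation sends $m$ to an element of $\mathscr M$ with eigenvalue $\beta_j+i$, hence to zero. Thus $\mathrm{Hom}(\hat\tau,\mathscr M)=\mathrm{Ext}^1(\hat\tau,\mathscr M)=0$. By induction on the length, the same holds for all holonomic $\mathscr M$ supported outside $V^\circ$.

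It follows that the natural map $H^0\iota_\dagger\mathscr N\to\hat\tau$ is surjective and split. Its source has no non-zero quotient supported outside $V^\circ$, so it is an isomorphism. The eigenvalues of $\theta_j$ on $\hat\tau$ lie in $\beta_j+\mathbb Z$. If no $\beta_j$ is an integer, no subquotient is supported outside $V^\circ$, and $\hat\tau$ is simple.

Now factor $\iota$ through the total space of $\bigoplus L_j^\vee$, which is proper over $V$, and apply [GRSSW, Proposition 3.5]. Locally on $X$, the connection $\mathscr N$ is a product of Kummer connections in the fibre variables. In each variable, the Fourier transform turns the $\dagger$-extension into the $+$-extension with inverse monodromy. This gives the second isomorphism.

The connection on $\mathcal U$ is regular, and unitary for real $\beta$. This gives regularity and the Hodge module structure. Since $a$ is affine, base change gives the solution spaces as in [GRSSW, Corollary 6.16]. ∎

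### 2.2 Local monodromy

From now on (1.1) holds. We are either in the *non-integral case*, where no $\beta_j$ is an integer, or in the *integral case*, where $s=1$ and $\beta\in\mathbb Z_{>0}$.

For $\emptyset\ne J\subseteq\{1,\dots,s\}$, let $D_J\subset W$ be the locus where the $\lambda_j$, $j\in J$, have a common zero with dependent differentials. Put $D=\bigcup D_J$. For $\lambda\notin D$ we regard $\Gamma$ as acting on the locally finite homology
$$E=H_n^{\mathrm{lf}}(U_\lambda,\mathcal L).$$

In the non-integral case $E=H_n(U_\lambda,\mathcal L)$, and $E$ is irreducible by Proposition 2.1. For rational $\beta$ its intersection form is non-degenerate. It is $(-1)^n$-symmetric if $\mathbb K=\mathbb Q$, and otherwise we rescale it to be Hermitian.

In the integral case $E=H_n(X,Z)$ with $Z=Z(\lambda)$. This is the dual of the solution space, and we pull back the intersection form from $H_{n-1}(Z)$. Lefschetz theory [Lam81] gives the following facts.

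- The integral lattice of $E$ is generated by Lefschetz thimbles.
- For odd $n$, the space $E$ is the vanishing homology of $Z$, which is non-degenerate and irreducible.
- For even $n$, the form is alternating, with radical $H_n(X)/H_n(Z)$ of dimension $p$.

The $D_J$ are the dual varieties of the closures of the non-zero orbits in $\overline Y$. By biduality they are irreducible and pairwise distinct. If $D_J$ is a hypersurface, then at its general point normal crossings fail at exactly one point of $X$. With $i=|J|$, the local equation there is
$$x_1\cdots x_{i-1}\,(x_1+\dots+x_{i-1}+x_i^2+\dots+x_n^2)=0.\tag{2.1}$$
By the Picard–Lefschetz–Pham formula [Pha65], a meridian of $D_J$ acts as a reflection or as the identity, with determinant
$$(-1)^{n+1-|J|}\prod_{j\in J}q_j.\tag{2.2}$$
These meridians generate $\Gamma$, and those of a fixed $D_J$ are conjugate.

## 3 Hypersurfaces that are singular along a line

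Our aim here is a Bertini theorem for sections vanishing to order two along a line. The linear system of their Hessians can have base points, which we control through the equations of $X$. In this section $L$ is any very ample bundle, $V=H^0(X,L)^\vee$, and $\hat X\subset V$ is the cone over $X$.

### 3.1 The quadratic equations of $X$

Lie superalgebras of the following kind appear in [GKR06, CP15]. Point 2 plays the role of Vermeire's condition $K_2$ [Ver01].

**Lemma 3.1.** *There is a graded Lie superalgebra $\mathcal B$, with $\mathfrak g\subset\mathcal B_0$ and with $\mathcal B_1=V$ odd, such that:*

1. *the components of $v\mapsto[v,v]$ generate the ideal of $\hat X$;*
2. *if $v,w\in V$ commute with some $0\ne\eta\in\mathcal B_2$, then $[v,w]\in\mathbb C\eta$.*

*Proof.* Let $\varpi$ be the highest weight of $V$, and put $c=(\varpi,\varpi)$ for the Killing form. Let $\mathcal B_0=\mathfrak g\oplus\mathbb Ch$, where $h$ is orthogonal to $\mathfrak g$, has $(h,h)=-1/c$, and acts as $1$ on $V$. Put $\mathcal B_{-1}=V^\vee$, with the bracket $\mathcal B_{-1}\otimes\mathcal B_1\to\mathcal B_0$ dual to the action.

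Let $\mathcal B$ be the minimal graded Lie superalgebra with this local part. The invariant form extends to $\mathcal B$ [Kac77, §1.2], and it is non-degenerate by minimality.

Let $C\in\mathfrak g\otimes\mathfrak g$ be the Casimir tensor, and let $x,y\in\mathcal B_i$ and $f\in\mathcal B_{-i}$. By the Jacobi identity, $[f,[x,y]]$ is up to sign the contraction of $f$ with
$$(C-i^2c)\big(x\otimes y-(-1)^iy\otimes x\big).$$
For $i=1$, minimality gives $\mathcal B_2=S^2V/\ker(C-c)=S^2V/V_{2\varpi}$. Point 1 is then Kostant's theorem on the equations of $\hat X$.

All highest weights $\mu$ of $\mathcal B_2$ satisfy $|\mu|<2|\varpi|$, and the eigenvalues of $C$ on $V_\mu\otimes V_{\mu'}$ are at most $(\mu,\mu')$. So $C-4c$ is invertible on $\mathcal B_2\otimes\mathcal B_2$. Hence commuting elements of $\mathcal B_2$ are proportional. In point 2, the element $[v,w]$ commutes with $\eta$, and the claim follows. ∎

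### 3.2 The Hessian along a line

**Proposition 3.2.** *Let $n\ge2$ and let $2K_X+nL$ be nef. Then there is a smooth rational curve $\ell\subset X$, with globally generated normal bundle $\mathcal N$, such that:*

1. *$H^0(X,L')\to H^0(\ell,L')$ is onto for every nef line bundle $L'$;*
2. *$H^0(X,\mathcal I_\ell\otimes L)\to H^0(\ell,\mathcal N^\vee\otimes L)$ is onto;*
3. *some $\lambda_0\in H^0(X,\mathcal I_\ell^2\otimes L)$ has a quadratic part $Q\in H^0(S^2\mathcal N^\vee\otimes L)$ whose determinant is non-zero with only simple zeros.*

*Proof.* Consider first any line $\ell=\langle x,y\rangle$ in $X\subset\mathbb PV$. Both $\mathcal N$ and $\mathcal N^\vee(1)$ are globally generated, so $\mathcal N=\mathcal O(1)^\nu\oplus\mathcal O^{n-1-\nu}$ for some $\nu$.

The tangent space of $\hat X$ at $z$ is $\hat T_z=\ker[z,-]=\mathfrak gz$. Both descriptions are linear in $z$. Hence the $\hat T_z$ with $z\in\ell$ have intersection $\hat T_x\cap\hat T_y$ and sum $\hat T_x+\hat T_y$. The intersection is the space of sections of the bundle $\hat T|_\ell$, which is an extension of $\mathcal N(-1)$ by $\mathcal O^2$. Therefore
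$$\dim(\hat T_x\cap\hat T_y)=\nu+2,\qquad\dim(\hat T_x+\hat T_y)=2+h^0(\mathcal N^\vee(1)).\tag{3.1}$$
In particular, the linear forms vanishing on $\ell$ surject onto $H^0(\mathcal N^\vee(1))$.

Let $H$ be the product of the fundamental line bundles of $X$. The curve chosen below will be a line for $H$. Each fundamental bundle then has degree $0$ or $1$ on it, and point 1 follows by multiplying sections. Point 2 follows from point 1 and the preceding paragraph applied to $H$.

For point 3 it suffices to show that the divisor $\{Q=0\}\subset\mathbb P(\mathcal N)$ is smooth. Indeed, smoothness means that the derivative of $Q$ along $\ell$ has no zero on $\mathbb P(\ker Q_z)$ for any $z$. This forces corank at most one and simple zeros of $\det Q$.

If $X$ contains no line for $L$, then $L\otimes H^{-2}$ is globally generated. Let $\ell$ be any line for $H$. The forms $Q$ then have no base point on $\mathbb P(\mathcal N)$, and Bertini's theorem applies. So assume that $X$ contains lines for $L$. These are also lines for $H$.

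*Step 1.* Fix $0\ne x\in\hat X$ and put $T=\hat T_x/\mathbb Cx$. The lines through $x$ form the scheme $\mathcal C=\{[v,v]=0\}\subset\mathbb PT$. At a line with invariant $\nu$ it has dimension $h^0(\mathcal N(-1))=\nu$. By (3.1) it is smooth there, and $\dim[v,T]=n-1-\nu$. Nefness gives $n\ge2\nu+4$ for every line.

A section singular at $x$ has the form $\varphi([x,-])$ with $\varphi\in\mathcal B_2^\vee$, and its Hessian at $x$ is $-\varphi([-,-])$. Applying $\mathfrak g$ to $[x,y]=0$ gives $[x,\hat T_y]=[y,\hat T_x]$. Hence the section is singular along the line $v$ exactly when $\varphi\in\mathcal F_v:=[v,T]^\perp$.

Let $v'\in\mathcal C$ with $[v,v']\ne0$. Since $v$ commutes with $[v,T]$, and likewise for $v'$, Lemma 3.1 gives
$$[v,T]\cap[v',T]=\mathbb C[v,v'].$$
So $\mathcal F_v\cap\mathcal F_{v'}$ has codimension $n-2-\nu'$ in $\mathcal F_v$. Call the elements of these subspaces, and the corresponding sections, *special at $x$*. As $v'$ moves in dimension $\nu'$, the special sections have codimension at least $\min(n-2-2\nu')\ge2$.

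*Step 2.* Let $I=\{(v,\varphi):\varphi\in\mathcal F_v\}$, taken over one component of $\mathcal C$. It is the kernel of a surjection from a trivial bundle onto $\mathcal N^\vee_{\mathcal C/\mathbb PT}(2)$. Its canonical bundle is therefore the pullback of $\mathcal O(n-2-2\nu)$.

Let $\Phi\subset\mathcal C$ be a component of a general non-empty fibre of $I\to\mathcal B_2^\vee$. By Step 1, $[v,v']=0$ for all $v,v'\in\Phi$. So the linear span of $\Phi$ lies in the fibre, and $\Phi$ is a linear space. Its normal bundle in $I$ is trivial, so $\omega_\Phi=\mathcal O(n-2-2\nu)$ is ample. Thus $\Phi$ is a reduced point.

Choose $\ell$ general in this component, and $\lambda_0$ general among the sections singular along $\ell$. We have just shown that $Q_x$ is injective on $\ker[v,-]/\mathbb Cv$, which is the fibre of $\mathcal O(1)^\nu\subset\mathcal N$. The map $Q\colon\mathcal O(1)^\nu\to\mathcal N^\vee(1)$ is a constant matrix, so it is injective at every point. Moreover, by Step 1, $\lambda_0$ is special at no point of $\ell$.

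*Step 3.* By Bertini's theorem, a singular point of $\{Q=0\}$ is a base point of the linear system. Take $x$ to be its image in $\ell$. The singular point is then a vector $w\in T\setminus\mathbb Cv$ in the kernel of the Hessian, with $\eta=[w,w]\in[v,T]$. By Step 2 we have $[v,w]\ne0$.

If $\eta=0$, put $v'=w$. Otherwise $v$ and $w$ commute with $\eta$, so $[v,w]=\kappa\eta$ with $\kappa\ne0$ by Lemma 3.1, and we put $v'=w-v/(2\kappa)$. In both cases $[v',v']=0\ne[v,v']$, and $v'$ lies in the kernel of the Hessian. So $\lambda_0$ is special at $x$, a contradiction. ∎

## 4 Criteria for density and arithmeticity

This section is independent of the preceding ones and collects the group theory that we need.

### 4.1 Groups generated by reflections

**Lemma 4.1.** *Let $\Gamma\subset\mathrm{GL}(E)$ be irreducible and generated by reflections, with $\dim E\ge3$.*

1. *If $\Gamma$ is not virtually abelian, then its Zariski closure contains $\mathrm{SL}(E)$ or equals $\mathrm{Sp}(E)$ or $\mathrm O(E)$.*
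2. *If $\Gamma$ is virtually abelian, then all its elements are semisimple. In that case $\Gamma$ is finite modulo scalars, or one of the generators has determinant $-1$.*

*Proof.* 1. The derived group $H$ of the identity component of the closure is semisimple and non-trivial. Let $A\subseteq E$ be an irreducible $H$-submodule of dimension at least $2$. Each generator $g$ satisfies $gA\cap A\ne0$, so $gA=A$. Hence $A=E$.

An irreducible connected semisimple group normalized by a reflection is $\mathrm{SL}$, $\mathrm{Sp}$ or $\mathrm{SO}$, by the theorem of Kazhdan–Margulis, Gabber and Beukers–Heckman [Kat90, Chapter 1]. In the last two cases each generator is a similitude fixing a hyperplane, hence an isometry.

2. A normal abelian subgroup of finite index is diagonalizable, which gives the first claim. If this subgroup is not scalar, some generator permutes its weight spaces non-trivially. Being a reflection, that generator exchanges two lines and has determinant $-1$. ∎

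### 4.2 Propagation of arithmeticity

We use the following result of Tits, Vaserstein, Raghunathan and Venkataramana, in the form given in [Ven14, Theorem 4].

**Theorem 4.2.** *Let $\mathbf G$ be an absolutely almost simple group over a number field, whose ranks at the archimedean places add up to at least $2$. Let $\mathbf U^\pm$ be the unipotent radicals of opposite proper parabolic subgroups defined over that field. A group of integral points of $\mathbf G$ that contains finite index subgroups of the integral points of $\mathbf U^+$ and $\mathbf U^-$ has finite index.*

Let $E$ be a non-degenerate Hermitian space over a cyclotomic field $\mathbb K\neq\mathbb Q$, or a non-degenerate symplectic or quadratic space over $\mathbb K=\mathbb Q$. Let $\mathbf G$ be $\mathrm{SU}(E)$, $\mathrm{Sp}(E)$ or $\mathrm{SO}(E)$, and let $\Gamma$ be a group of isometries preserving a lattice.

For a subspace $A$ put $\mathbf G_A=\{g\in\mathbf G:(g-1)E\subseteq A\}$. This group fixes $A^\perp$ pointwise. Call $A$ **full** if $\Gamma$ contains a finite index subgroup of the integral points of $\mathbf G_A$. Subspaces and $\Gamma$-translates of full subspaces are full. The next criterion is in the spirit of [SV14].

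**Proposition 4.3.** *Let $\Gamma\cap\mathbf G$ be Zariski dense in $\mathbf G(\mathbb C)$. Then $\Gamma$ is arithmetic if there is a full subspace $A$ of one of the following types.*

(a) *$E$ is Hermitian or symplectic, and $A$ is a totally isotropic plane.*

(b) *$E$ is quadratic, and $A$ has dimension $3$ and a radical of dimension $2$.*

(c) *$E$ is Hermitian, and $A$ is non-degenerate, isotropic, and of Witt index at least $2$ at some archimedean place.*

*Proof.* Choose an isotropic vector $0\ne u\in A$, and let $\mathbf U$ be the unipotent radical of the stabilizer of $\mathbb Ku$. Its abelianization is $u^\perp/\mathbb Ku$. Let $B/\mathbb Ku$ be the largest $\mathbb K$-subspace contained in the $\mathbb Q$-span of the image of $\Gamma\cap\mathbf U$.

The space $B$ is invariant under the stabilizer of $u$ in $\Gamma$. It contains $A\cap u^\perp$, so $B\ne\mathbb Ku$. Suppose that $B\ne u^\perp$. Then both $B$ and $B^\perp$ have codimension at least $2$.

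In cases (a) and (b), let $A_0$ be the radical of $A$. The translates of $\wedge^2A_0$ span $\wedge^2E$, or its primitive part in the symplectic case. So no non-zero decomposable two-form vanishes on all of them. By density there is $\gamma\in\Gamma$ with
$$\gamma A_0\cap B=\gamma A_0\cap B^\perp=0 .$$
Choose $0\ne x\in\gamma A_0\cap u^\perp$. The space $A'=\gamma A\cap u^\perp$ is full, and $\mathbf G_{A'}$ fixes $u$. Hence $B$ is invariant under a unipotent $g\in\mathbf G_{A'}$ for which $g-1$ in case (a), or $(g-1)^2$ in case (b), is a non-zero multiple of $\langle-,x\rangle x$. This forces $x\in B$ or $x\in B^\perp$, a contradiction.

In case (c) we may assume $A\ne E$. Let $\pi$ be the orthogonal projection onto $A$. By density there is $\gamma\in\Gamma$ such that $\gamma A$ meets both $B$ and $B^\perp$ in codimension at least $2$, and such that $\langle\gamma\pi\gamma^{-1}u,u\rangle\ne0$.

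Then $A'=\gamma A\cap u^\perp$ is a non-degenerate hyperplane of $\gamma A$, and it is indefinite at some place. By Borel's density theorem, $\Gamma\cap\mathbf G_{A'}$ acts irreducibly on $A'$. It acts trivially on $A'^\perp$ and preserves $B$. So $A'\subseteq B$ or $A'\subseteq B^\perp$, again a contradiction.

Thus $B=u^\perp$, and $\Gamma\cap\mathbf U$ has finite index in the integral points of $\mathbf U$. By density, some $\Gamma$-conjugate of $\mathbf U$ is opposite to $\mathbf U$. Now Theorem 4.2 applies. ∎

### 4.3 Local systems on a line

Let $\mathcal K$ be a rank one local system on $\mathbb P^1\setminus\Sigma$, with $|\Sigma|\ge5$. Assume that all local monodromies differ from $1$ and that at least three equal $-1$. Let $\Delta$ be a disc containing all of $\Sigma$ except one of these three points, and put $M=H_1(\Delta\setminus\Sigma,\mathcal K)$.

The space $M$ has dimension $|\Sigma|-2$. If the local monodromies are $e^{2\pi i\mu_z}$ with $0<\mu_z<1$, its intersection form has signature
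$$\Big(\sum\mu_z-1,\ \sum(1-\mu_z)-1\Big)\tag{4.1}$$
by [DM86, §2].

Fix two points $z_0,z_1\in\Sigma\cap\Delta$. Let $\Pi'\subset\mathrm{GL}(M)$ be generated by the full twists along all arcs from $z_0$ to $z_1$. If the two points have the same monodromy, we may use half twists instead.

The arithmeticity of the full braid group image, which is a step in the next proof, is a case of [MN23, Theorem 3] when $\mathbb K\neq\mathbb Q$. We give a direct argument modelled on [Loo97].

**Lemma 4.4.** *The Zariski closure of $\Pi'$ contains $\mathrm{SL}(M)$ or $\mathrm{Sp}(M)$. If the local monodromies are roots of unity generating the field $\mathbb K$, then $M$ is isotropic over $\mathbb K$. If in addition $M$ has Witt index at least $2$ at some archimedean place, then $\Pi'$ is arithmetic.*

*Proof.* Let $\Pi$ be generated by $\Pi'$ and the pure braids. It is generated by reflections, and it is irreducible, for instance by Proposition 2.1 for $\mathbb P^1$. Its subgroup $\Pi'$ is normal and not central.

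Let $\Delta_1\subset\Delta$ be a disc containing just two points of $\Sigma$, both with monodromy $-1$. Its boundary defines an isotropic class $u\ne0$, and the twist along this boundary is a non-trivial transvection. By Lemma 4.1 the closure of $\Pi$ contains $\mathrm{SL}(M)$ or $\mathrm{Sp}(M)$. The same follows for $\Pi'$.

Filling in $\Delta_1$ identifies $u^\perp/\mathbb Ku$ with the homology $M'$ of the local system with these two punctures forgotten. Push $\Delta_1$ around a loop $g$ with trivial holonomy. The resulting braid fixes $u$ and acts trivially on $M'$. Modulo $u$, it changes an arc leaving $\Delta_1$ from one of the two punctures by $\pm[g]$.

So this braid lies in the unipotent radical attached to $u$, and its image in the abelianization is a fixed non-zero multiple of $[g]$. The classes $[g]$ span $M'$ over $\mathbb Q$, because the rational homology of the associated cyclic cover surjects onto $M'$. By Theorem 4.2, $\Pi$ is arithmetic. By Margulis' normal subgroup theorem [Mar91], the infinite normal subgroup $\Pi'$ has finite index. ∎

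## 5 Reduction to a line

We now compare $E$ with the homology of a local system on a line. Assume that $n\ge2$ and that $2K_X+nL_1$ is nef. Fix $\ell$, $\lambda_0$ and $Q$ as in Proposition 3.2 for $L=L_1$, and put $e=L_1\cdot\ell$.

We call the zeros $b_1,\dots,b_k$ of $\det Q$ *pinch points*. Their number is
$$k=(n-1)e-2\deg\mathcal N=\big(2K_X+(n-1)L_1\big)\cdot\ell+4.\tag{5.1}$$
In particular $e+k\ge4$.

### 5.1 The limit on the normal bundle

Let $\lambda''\in W_1$ and $\lambda_j\in W_j$, $j\ge2$, be general. Let $\lambda'\in W_1$ be either zero or a general section vanishing on $\ell$. Put
$$\lambda_1=\lambda_0+\varepsilon\lambda'+\varepsilon^2\lambda''.$$
For small $\varepsilon>0$ the point $\lambda$ lies outside $D$. We use this ray as base point.

Take coordinates $(z,y)$ near a disc in $\ell=\{y=0\}$. As $\varepsilon\to0$, the function $\varepsilon^{-2}\lambda_1(z,\varepsilon y)$ converges locally uniformly to
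$$F=Q_z(y)+2a_z(y)+\mu(z)=Q_z(y-y_0(z))+R(z),\qquad R=\mu-Q^{-1}(a).$$
Here $2a$ is the linear part of $\lambda'$ and $\mu=\lambda''|_\ell$. The other $\lambda_j$ converge to $\lambda_j|_\ell$.

If $\lambda'=0$, then $R$ is a holomorphic section with $e$ simple zeros. In general the residue of $R$ at $b_i$ is a fixed non-zero multiple of the square of the value of $a$ on $\ker Q_{b_i}$. These $k$ values can be prescribed freely, by Proposition 3.2 and the sequence
$$0\to\mathcal N\xrightarrow{Q}\mathcal N^\vee\otimes L_1\to\bigoplus_i\mathbb C_{b_i}\to0,$$
in which $H^1(\mathcal N)=0$. So for general $\lambda'$ the section $R$ has simple poles at the pinch points and $e+k$ simple zeros.

In both cases, *every motion of the zeros of $R$ in $\ell\setminus\{b_i\}$ is induced by a motion of $(\lambda',\lambda'')$*. Indeed, one first adjusts $a$ to the residues and then solves for $\mu$.

Call the pinch points and the zeros of $R$ and of the $\lambda_j|_\ell$, $j\geq2$, *marked*. Over an unmarked point $z$, choose affine coordinates on $\mathcal N_z$ in which $F=R(z)(1-\sum\xi_i^2)$. The real unit ball then has its boundary on $\{F=0\}$. The possible choices of this ball form a contractible space.

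Together with an orientation and a branch of $\mathcal L$, the ball spans a rank one local system $\mathcal K$. Put
$$t=(-1)^{n-1}q_1 .$$
The local monodromy of $\mathcal K$ is:

- $t$ at a zero of $R$;
- $q_j$ at a zero of $\lambda_j$;
- $-1$ at a pinch point if $\lambda'=0$, and $-t^{-1}$ if $\lambda'$ is general.

For cubic surfaces this recovers the weights $\frac16(2,2,2,2,2,1,1)$ of [DGK05].

Let $\Delta\subset\ell$ be a closed disc with no marked point on its boundary. Let $M$ be the first homology of $\mathcal K$ on $\Delta$, computed with chains that avoid the pinch points but may end at the other marked points.

Sweeping the balls along a cycle gives a compact $n$-chain with boundary on the limit divisor. This divisor has normal crossings near the chain, so the chain persists for small $\varepsilon$. We obtain a linear map
$$\Psi\colon M\to E,$$
which is defined over $\mathbb K$ when $\beta$ is rational.

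Call an arc in $\Delta$ *admissible* if it joins a zero of $R$ to another zero of $R$ or to a zero of some $\lambda_j$, and meets no further marked point. Let $\sigma_c$ be the half twist along $c$ in the first case and the full twist in the second. It multiplies $[c]$ by $-t$ and by $tq_j$, respectively.

**Proposition 5.1.** *The loci $D_{\{1\}}$ and $D_{\{1,j\}}$ are hypersurfaces. For each admissible arc $c$, one of them has a meridian with vanishing cell $\Psi[c]$, whose monodromy $\rho_c$ satisfies $\rho_c\Psi=\Psi\sigma_c$.*

*Proof.* Fix cycles representing a basis of $M$. Move the zero of $R$ along $c$ until it meets the other endpoint, dragging these cycles along. All chains swept out stay in a compact part of $\mathcal N$ away from the fibres over the pinch points.

In this region the limit divisor has normal crossings during the motion. At the end it acquires a single point of type (2.1), with $J=\{1\}$ or $J=\{1,j\}$, and the chain over $c$ shrinks to that point.

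Both properties are stable under small perturbations. So for small $\varepsilon$, the sections having such a point near the given one form a smooth local branch $D'$ of $D_J$, of codimension one. Perturb the path of sections slightly, so that it ends at a general point of $D'$ and otherwise avoids $D$. This defines a meridian.

Our chains are transported along this meridian inside the rescaled compact region. There the transport agrees with that for the limit divisor, which is given by $\sigma_c$. Finally, arcs of both kinds exist for general $\lambda'$ and suitable $\Delta$, which gives the first assertion. ∎

### 5.2 Non-vanishing of the limit cycles

**Lemma 5.2.** *Let $\Delta_0\subset\Delta$ be a disc whose only marked points are two or three pinch points. Then $\Psi$ is injective on $H_1(\Delta_0\setminus\{b_i\},\mathcal K)$ in each of the following situations:*

(i) *the non-integral case with $t\ne1$ and $\lambda'=0$;*

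(ii) *$t=1$ and $s\ge2$;*

(iii) *$t=1$, $s=1$ and $k\ge4$.*

*Proof.* The group in question is $H_1(C_0,\mathbb C)$, where $C_0\to\Delta_0$ is the double cover defined by $\sqrt{\det Q}$. Suppose that $\Psi(\gamma)=0$.

Regularize each ball by going once around $\{F=0\}$ at its boundary. This gives a compact cycle in $U_\lambda$. It represents $(1-q_1)\Psi(\gamma)$ if $q_1\ne1$, and the tube over $\partial\Psi(\gamma)$ if $q_1=1$. In both cases it is homologous to zero.

Integrate $f\,\Omega\prod\lambda_j^{-\alpha_j}$ over this cycle, where $\alpha\in\beta+\mathbb Z^s$ and $f\in H^0(X,\bigotimes L_j^{\alpha_j-\beta_j})$. Multiply by $\varepsilon^{2\alpha_1-n+1}$ and let $\varepsilon\to0$. The integral over each fibre is Euler's beta integral, and we obtain
$$\frac{1}{(\alpha_1-1)!\,\big(\frac{n-1}2-\alpha_1\big)!}\int_\gamma f\,R^{\frac{n-1}2-\alpha_1}\prod_{j\ge2}\lambda_j^{-\alpha_j}\,\frac{\Omega(z)\,dz}{\sqrt{\det Q}}=0 .$$
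Here the factorials are values of the gamma function, and $\Omega(z)$ is the nowhere vanishing coefficient of $\Omega$ along $\Delta$.

In case (i), let $\alpha_1-\beta_1$ tend to infinity. In case (ii), take $\alpha_1=\frac{n-1}2$ and let $\alpha_2-\beta_2$ tend to infinity. The constant in front is non-zero in both cases. By Proposition 3.2(1) and Runge's theorem, $\int_\gamma g\,dz/\sqrt{\det Q}=0$ for every holomorphic function $g$ on $\Delta_0$. These forms span $H^1(C_0,\mathbb C)$, so $\gamma=0$.

In case (iii), take $\alpha_1=\frac{n-1}2$. Then $f|_\ell$ runs through all sections of $\mathcal O(k/2-2)$. The integrands are therefore all holomorphic differentials of the compact curve $w^2=\det Q$. Since $\Psi$ is defined over $\mathbb Q$, we may take $\gamma$ rational. Then $\gamma$ vanishes in the homology of the compact curve. As $k\ge4$, the group $H_1(C_0)$ injects into that homology. ∎

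## 6 Monodromy groups of tautological systems

It remains to combine the reduction to a line with the criteria of Section 4.

### 6.1 Several line bundles

**Proposition 6.1.** *Assume one of the following:*

- *$2K_X+(n-1)L_1$ is nef, and $n$ is odd if we are in the integral case;*
- *$s=1$ and $(X,L)=(\mathbb P^2,\mathcal O(5))$.*

*Then $N\ge3$, and $\Gamma$ is not virtually abelian. For rational $\beta$, there is a full subspace of one of the types in Proposition 4.3.*

*Proof.* The assumptions imply $n\ge2$. By (5.1) we have $k\ge4$, except that $k=3$ for plane quintics.

*The case $t\ne1$.* Take $\lambda'=0$, and let $\Delta$ contain all marked points except one pinch point. We are then in the setting of Section 4.3. Admissible arcs exist: if $e=1$, then $s\ge2$, since otherwise (1.1) would make $\beta$ an integer.

Let $\Pi'$ be generated by the $\sigma_c$ for all admissible arcs with two fixed endpoints. By Lemma 4.4 it is irreducible and not virtually abelian. The kernel of $\Psi$ is $\Pi'$-invariant by Proposition 5.1, and $\Psi\ne0$ by Lemma 5.2. So $\Psi$ is injective, which gives the first two claims.

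Let $\beta$ be rational and put $A=\Psi(M)$. Each $\rho_c$ acts non-trivially on $A$, so its root lies in $A$ and is not orthogonal to $A$. By irreducibility, the form on $A$ is a non-zero multiple of the intersection form of $M$. The $\rho_c$ act trivially on $A^\perp$.

If $k\ge4$, both entries of (4.1) are at least $2$. For plane quintics $t$ has order $10$, and a Galois conjugate of $\mathcal K$ has three weights $\frac12$ and five weights $\frac3{10}$. Its signature is $(2,4)$.

By Lemma 4.4, $A$ is full. It is of type (c) if $\mathbb K\ne\mathbb Q$. If $\mathbb K=\mathbb Q$, it is symplectic of dimension at least $4$ and contains a subspace of type (a).

*The case $t=1$.* Let $\Delta$ contain $b_1,b_2,b_3$ and the following further marked points:

- two zeros of $R$ if $s=1$, with $\lambda'$ general;
- one zero of $R$ and one zero of each $\lambda_j$, $j\ge2$, if $s\ge2$, with $\lambda'=0$.

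The local system $\mathcal K$ extends over the zeros of $R$. Let $M_0\subset M$ consist of the classes without boundary at these zeros. Each $\sigma_c$ becomes isotopic to the identity when the zeros of $R$ are forgotten. So $\sigma_c$ fixes $M_0$, while it multiplies $[c]$ by $\zeta\ne1$, where $\zeta$ is $-1$ or $q_j$.

Let $c_0$ be an admissible arc missing a disc $\Delta_0$ around $b_1,b_2,b_3$. For $i=1,2$, let $\gamma_i$ be a simple loop in $\Delta_0$ around $b_i$ and $b_{i+1}$, and let $c_i$ be a band sum of $c_0$ with $\gamma_i$. The holonomy along $\gamma_i$ is trivial, so $[c_i]=[c_0]+[\gamma_i]$.

Put $\delta=\Psi[c_0]$ and $u_i=\Psi[\gamma_i]$. By Lemma 5.2 the $u_i$ span a plane $A_0$. We claim that $\delta\notin\Psi(M_0)$. Otherwise each $\Psi[c_i]$, $i=0,1,2$, would be both fixed by $\rho_{c_i}$ and multiplied by $\zeta$. It would then vanish, giving $u_1=u_2=0$.

Hence $\delta$, $\delta+u_1$ and $\delta+u_2$ are independent roots of reflections that fix $A_0$ pointwise. The element $g_i=\rho_{c_i}\rho_{c_0}^{-1}$ fixes $A_0$ and satisfies
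$$g_i\delta=\delta+(1-\zeta^{-1})u_i .$$
It is not semisimple, so $\Gamma$ is not virtually abelian by Lemma 4.1.

Let $\beta$ be rational. An isometric reflection fixes exactly the orthogonal complement of its root. So $A=A_0+\mathbb K\delta$ has radical $A_0$.

If $\mathbb K=\mathbb Q$, the form is symmetric. Then $\mathbf G_A$ is a Heisenberg group with abelianization $\mathrm{Hom}(A/A_0,A_0)$, and $g_1,g_2$ generate a lattice in it. Thus $A$ is full of type (b).

If $\mathbb K\ne\mathbb Q$, then $s\ge2$ and $\dim M/M_0=1$. Let $A_1$ be the span of the roots $\Psi[c]$ of all admissible arcs. Its radical $A_2=A_1\cap\Psi(M_0)$ has codimension one. The group $\mathbf G_{A_1}$ is a central extension of $\mathrm{Hom}(A_1/A_2,A_2)\cong A_2$ by $\mathbf G_{A_2}$.

Conjugation by the $\rho_c$ acts on this quotient through the scalars $q_2^{-1},\dots,q_s^{-1}$, which generate $\mathbb K$. So the images of the conjugates of $g_1$ and $g_2$ span $A_0$ over $\mathbb Q$. The commutator of elements with images $x,x'\in A_0$ is
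$$1+\kappa\big(\langle-,x\rangle x'-\langle-,x'\rangle x\big)$$
for a fixed $\kappa\ne0$. These commutators generate a lattice in $\mathbf G_{A_0}$. Thus $A_0$ is full of type (a). ∎

*Proof of Theorem 1.2(2).* Renumber so that $2K_X+(n-1)L_1$ is nef. By Proposition 6.1 and Lemma 4.1, the group $\mathcal G$ contains $\mathrm{SL}_N$ or is symplectic or orthogonal.

By Proposition 5.1 and (2.2), $\Gamma$ contains elements of determinants $\pm q_1$ and $\pm q_1q_j$. So $\mathcal G$ can be symplectic or orthogonal only if all $q_j=-1$. Conversely, in that case $\Gamma$ preserves the $(-1)^n$-symmetric intersection form. The same determinants and (2.2) show that $\det\Gamma$ is infinite exactly when $\beta\notin\mathbb Q^s$. This proves (a).

Point (b) now follows from Propositions 6.1 and 4.3. ∎

### 6.2 One line bundle

*Proof of Theorem 1.3.* Let $r$ be the index of $X$, so that $\beta=r/d$, where $L$ is $d$ times a primitive class. Recall that $r\le n+1$, with equality only for $\mathbb P^n$. The locus $D$ is irreducible, and if it is a hypersurface, its meridians have determinant $e^{\pi i(n-2\beta)}$. We distinguish four cases, which together cover all possibilities.

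*Case 1: $2\beta\le n-1$, and $n-2\beta$ is not an even integer.* Proposition 6.1 applies. Lemma 4.1 gives the stated Galois group, and Proposition 4.3 gives arithmeticity.

*Case 2: $n-2\beta$ is an even integer $\ge0$.* Let $\Lambda$ be the lattice generated by the thimbles if $\beta\in\mathbb Z$. Otherwise let it be generated by the vanishing cycles of the double cover of $X$ branched along $Z$. It spans $E$ and carries an alternating form. The generators form one $\Gamma$-orbit up to sign, and $\Gamma$ is generated by their transvections.

Two of the generators have intersection number $1$. For $n=1$ this is clear, since $d=4$. For $n\ge2$, take $\lambda'$ general, so that $R$ has $e+k\ge4$ zeros. Two consecutive arcs joining three zeros give, by Proposition 5.1, the vanishing cycles of a deformed $A_2$-singularity. Such a pair also shows that the generators form a single orbit including signs.

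So $\Lambda$ is a skew-symmetric vanishing lattice. Let $j\colon\Lambda\to\mathrm{Hom}(\Lambda,\mathbb Z)$ be given by the form. By Janssen's theorem [Jan83, Theorem 2.5], $\Gamma$ contains every isometry acting trivially on $\mathrm{Hom}(\Lambda,\mathbb Z)/j(2\Lambda)$. These have finite index among the isometries fixing the radical. This gives both arithmeticity and the Galois group.

*Case 3: $n-1<2\beta<n$.* Here $d\ge3$. For $n\ge2$, the inequality $2r>d(n-1)$ leaves
$$(X,d)=(\mathbb P^2,5),\ (\mathbb P^2,4),\ (\mathbb P^1\times\mathbb P^1,3),\ (\mathbb P^3,3),\ (\mathbb P^4,3).$$
The first pair is treated as in Case 1.

In the other four, $E$ is an eigenspace in the homology of a cyclic cover, of signature $(1,6)$, $(1,9)$, $(1,4)$ and $(1,10)$ respectively. By [Kon00, Kon02, ACT02, ACT11], the period map identifies the moduli space birationally with an arithmetic ball quotient. So $\Gamma$ is arithmetic, and $\mathcal G\supseteq\mathrm{SL}_N$ by Borel's density theorem.

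For $n=1$ we have $d\ge5$, and $E$ has signature $(1,d-3)$. The irreducible group $\Gamma$ is therefore infinite modulo scalars. Its generators have determinant different from $\pm1$, so Lemma 4.1 gives $\mathcal G\supseteq\mathrm{SL}_N$.

For $d=5,6,8,12$ the group is one of the arithmetic lattices of [DM86, Mos86]. For the other even $d$, arithmeticity is the case of [MN23, Theorem 3] with covering degree $d/2\notin\{3,4,6\}$ and $d$ branch points of exponent $1$. Any half of the points serves as the subset required there.

*Case 4: $2\beta>n$.* We must show that $\Gamma$ is finite. By Proposition 2.1 we may replace $G$ by the simply connected cover of $\mathrm{Aut}^0(X)$.

If $d\ge2$, then $(X,d)$ is $(\mathbb P^n,2)$ or $(\mathbb P^1,3)$. Let $d=1$. If the Picard number is at least $2$, then $X$ is $\mathbb P^a\times\mathbb P^a$, $\mathbb P^a\times Q^{a+1}$ or $\mathbb P(T_{\mathbb P^a})$, by Wiśniewski's classification of Fano manifolds with $2r>n$ [Wis]. For Picard number one, the classical types have the following invariants.

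| $X$ | $n$ | $r$ |
|---|---|---|
| $\mathrm{Gr}(a,b)$ | $a(b-a)$ | $b$ |
| $\mathrm{IG}(a,b)$ | $a(b-a)-\binom a2$ | $b-a+1$ |
| $\mathrm{OG}(a,b)$, $b\ge2a+3$ | $a(b-a)-\binom{a+1}2$ | $b-a-1$ |
| spinor variety of $D_a$ | $\binom a2$ | $2a-2$ |

Adding the exceptional types, we find that all cases with $2\beta>n$ fall into two lists.

(A) $(\mathbb P^n,2)$ and $(\mathbb P^1,3)$; and, with $d=1$, the varieties $\mathbb P^n$, $Q^n$, $\mathrm{Gr}(2,b)$, $\mathrm{Gr}(3,b)$ for $b\le8$, $\mathrm{IG}(3,6)$, the spinor varieties of $D_5,D_6,D_7$, $E_6/P_1$, $E_7/P_7$, $\mathbb P^a\times\mathbb P^a$ and $\mathbb P^a\times Q^{a+1}$.

(B) With $d=1$, the varieties $\mathbb P(T_{\mathbb P^a})$, $\mathrm{OG}(2,b)$, $\mathrm{IG}(2,b)$, $G_2/P_2$, $F_4/P_1$, $F_4/P_4$, $E_6/P_2$, $E_7/P_1$ and $E_8/P_8$.

In list (A), the group $G\times\mathbb C^*$ has an open orbit in $W$ [SK77]. The first order equations then give $N\le1$, and $\Gamma$ is finite by (2.2).

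In list (B), $n$ is odd, and the non-zero weights of $W$ are roots, each of multiplicity one. Let $W^0$ be the zero weight space. By $\mathfrak{sl}_2$-theory, $\mathfrak g\lambda+W^0=W$ for general $\lambda\in W^0$. So a general section is conjugate into $W^0$, and a maximal torus acts on its zero locus $Z$ with finitely many fixed points.

By the Białynicki-Birula decomposition, the cohomology of $Z$ is spanned by algebraic classes. The vanishing lattice is then definite by the Hodge–Riemann relations, and $\Gamma$ is finite. In this situation the group is identified with a Weyl group in [BBP26].

In Cases 1 to 3 the group $\mathcal G$ is infinite, which completes the proof of point 1. ∎
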